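\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\rest}{\mathbin{\restriction}}
\newcommand{\addM}{\mathrm{add}(\mathcal{M})}
\newcommand{\DC}{\mathrm{DC}}
\DeclareMathOperator{\p}{p}
\DeclareMathOperator{\uB}{uB}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Col}{Col}

\begin{document}

\title{The consistency strength of the Baire property in $L(\mathbb{R},\mathrm{uB})$}
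\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the statement ``every set of reals in $L(\RR,\uB)$ has the Baire property'' is consistent relative to ZFC alone, where $\uB$ is the collection of universally Baire sets. This answers a question of Schindler and Wilson, whose upper bound was a virtually Shelah cardinal. The same ccc forcing shows without large cardinals that ZF + $\DC_{\omega_1}$ + ``every set of reals has the Baire property'' is consistent, which answers a question of Woodin. We also show that the first statement together with CH has exactly the strength of a virtually Shelah cardinal.
\end{abstract}

\maketitle

\section{Introduction}

Call a set $Y \subset \omega^\omega$ \emph{universally Baire} if for every poset $\mathbb{Q}$ there are trees $T$ and $\tilde{T}$ on $\omega \times \Ord$ such that $Y = \p[T]$ and the projections $\p[T]$ and $\p[\tilde{T}]$ are complementary, both in $V$ and in every generic extension by $\mathbb{Q}$ (Feng, Magidor, and Woodin \cite[Theorem 2.1]{FMW}). Let $\uB$ be the collection of these sets. We identify $\omega^\omega$ with a cocountable subspace of $2^\omega$ and call the elements of either space reals.

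Schindler and Wilson \cite[Theorem 1.2]{SW} proved that each of the following is equiconsistent with a large cardinal that they call \emph{virtually Shelah}: the perfect set property for universally Baire sets, the perfect set property for all sets of reals in $L(\RR,\uB)$, and the Lebesgue measurability of all sets of reals in $L(\RR,\uB)$. For the Baire property in $L(\RR,\uB)$ they obtained the same upper bound and asked for the exact strength \cite[Question 5.5]{SW}.

Shelah \cite{Sh} showed that the Baire property in $L(\RR)$ needs no large cardinal, but his model does not answer this question. If some universally Baire set lacks the perfect set property, then $L(\RR,\uB)$ contains every subset of $\omega_1$. Below a virtually Shelah cardinal one must therefore handle definitions with uncountable parameters, and in particular the additivity $\addM$ of the meager ideal must exceed $\omega_1$ (see Section \ref{sec:CH}).

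This leads to two older problems. Woodin asked for a model of ZF + $\DC_{\omega_1}$ in which every set of reals has the Baire property. Judah asked whether large cardinals are needed to combine the Baire property for projective sets with $\addM > \omega_1$. Solutions from the consistency of ZFC were published by Judah and Shelah \cite{JS}, but that paper was retracted in 2020 because of an irreparable gap, and we know of no later proof. Our main result settles all three questions.

\begin{thm}\label{thm:main}
The following theories are equiconsistent.
\begin{enumerate}
\item\label{main:zfc} ZFC.
\item\label{main:uB} ZFC + ``every set of reals in $L(\RR,\uB)$ has the Baire property.''
\item\label{main:proj} ZFC + $\addM > \omega_1$ + ``every projective set has the Baire property.''
\item\label{main:DC} ZF + $\DC_{\omega_1}$ + ``every set of reals has the Baire property.''
\end{enumerate}
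\end{thm}

We will derive it from a forcing theorem that applies over every model of ZFC, for example with $\kappa = (2^\omega)^+$.

\begin{thm}\label{thm:forcing}
Let $\kappa$ be an uncountable regular cardinal such that $\lambda^\omega < \kappa$ for all $\lambda < \kappa$. Then some ccc poset of cardinality $\kappa$ forces the following statements.
\begin{enumerate}
\item\label{f:add} $\addM = 2^\omega = \kappa$.
\item\label{f:BP} Every set of reals definable from a sequence of fewer than $\kappa$ ordinals has the Baire property.
\item\label{f:uB} Every universally Baire set is a union of fewer than $\kappa$ Borel sets.
\end{enumerate}
\end{thm}

Over $L$ we may take $\kappa = \omega_2$. The next theorem shows that the continuum cannot be made smaller without restoring the full strength of the upper bound of Schindler and Wilson.

\begin{thm}\label{thm:CH}
Over ZFC, the following have the same consistency strength.
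\begin{enumerate}
\item\label{ch:vS} The existence of a virtually Shelah cardinal.
\item\label{ch:CH} CH + ``every set of reals in $L(\RR,\uB)$ has the Baire property.''
\item\label{ch:add} $\addM = \omega_1$ + ``every set of reals in $L(\RR,\uB)$ has the Baire property.''
\end{enumerate}
\end{thm}

The general plan for Theorem \ref{thm:forcing} is that of Shelah \cite{Sh}: amalgamate copies of the forcing until any two Cohen reals are conjugate, and then argue as in Solovay \cite{So}. The difficulty is to preserve the ccc when the amalgamation is over a Cohen real together with an uncountable initial segment of the construction. We do this by changing the amalgam. Our conditions are open subsets of a space of finite stems, and openness is tested at one coordinate at a time, with only the predecessors of that coordinate allowed to vary. This admits more conditions than the usual amalgam does. The extra conditions force Cohen reals over an initial segment to have a simple form (Lemma \ref{lem:core}), and they allow us to delete coordinates from the middle of the construction (Proposition \ref{prop:restriction}).

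Several ingredients have precedents. Dominating reals along a wellfounded partial order go back to Hechler \cite{He}. Lemma \ref{lem:sweet} is an analogue of Shelah's sweetness \cite{Sh} and of its topological form due to Stern \cite{St}. Corollary \ref{cor:restriction} is modeled on the restriction lemmas for Suslin and template iterations (see Judah and Shelah \cite{JSsouslin} and Brendle \cite{Br}). Statement \ref{f:uB} of Theorem \ref{thm:forcing} parallels the theorem of Larson, Neeman, and Shelah \cite{LNS} that in a random extension every universally measurable set is a union of $(2^\omega)^V$ Borel sets. We use no result of \cite{JS}.

Section \ref{sec:stems} introduces the spaces of stems and Section \ref{sec:construction} constructs the poset. In Section \ref{sec:restriction} we analyze its subposets and prove the ccc, and in Section \ref{sec:cohen} we obtain the Baire property for definable sets. The three theorems are proved in Sections \ref{sec:main} and \ref{sec:CH}.

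\section{Spaces of stems}\label{sec:stems}

An \emph{index set} is a set $I$ with a wellfounded strict partial order $\prec$ and a partition into \emph{binary} and \emph{dominating} indices, such that the binary indices are minimal. We write $I_{\prec i}$ for the set of predecessors of $i$. A subset of $I$ is \emph{initial} if it is closed under predecessors.

A \emph{stem} on a set $X \subset I$ is a finite partial function $s$ on $X$ such that $s(i) \in 2^{<\omega}$ if $i$ is binary, and $s(i)$ is a pair $(t^s_i,u^s_i)$ with $t^s_i \subset u^s_i \in \omega^{<\omega}$ if $i$ is dominating. The pair $(t,u)$ should be thought of as describing a function that begins with $t$, is at least $u$ on the domain of $u$, and is infinite afterward. Let $S(X)$ be the set of stems on $X$. A stem $r$ \emph{refines} $s$ if $\dom(s) \subset \dom(r)$ and the following hold for $i \in \dom(s)$:
\begin{itemize}
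\item if $i$ is binary then $s(i) \subset r(i)$;
\item if $i$ is dominating then $t^s_i \subset t^r_i$, $|u^s_i| = |u^r_i|$, and $u^s_i \le u^r_i$ pointwise.
\end{itemize}
For a dominating index $i \in \dom(s)$ and $j < \omega$, the stem $s +_i j$ is obtained by appending $j$ to $u^s_i$. We write $s + j$ when $i$ is understood. Note that $s + j'$ refines $s + j$ if $j' \ge j$.

If $J \subset J'$ are initial, $O \subset S(J')$, and $k \in S(J' \setminus J)$, then the \emph{section} of $O$ at $k$ is
\[ O_k = \{l \in S(J) : l \cup k \in O\}. \]
The set $J$ will be clear from the context.

\begin{defn}\label{defn:open}
Fix $Z \subset S(I)$. By recursion on the height of an initial set $J$, call a set $O \subset S(J)$ \emph{open} if it satisfies the following conditions.
\begin{enumerate}
\item[(O1)] $O$ is closed under refinement.
\item[(O2)] For every dominating index $i \in J$ and every $k \in S(J \setminus I_{\prec i})$ with $i \in \dom(k)$,
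\[ Z \cap O_k \subset \cl\Big(Z \cap \bigcup_{j<\omega} O_{k +_i j}\Big), \]
where the sections and the closure are taken in $S(I_{\prec i})$.
\end{enumerate}
\end{defn}

For example, a set that is closed under refinement and under all the operations $s \mapsto s +_i j$ is open. The definition depends on $Z$ only through the sets $Z \cap S(I_{\prec i})$.

\begin{lem}\label{lem:topology}
The open sets form a topology. If $J \subset J'$ are initial, then the restriction map $S(J') \to S(J)$ is continuous, and so is the map $l \mapsto l \cup k$ from $S(J)$ to $S(J')$ for every $k \in S(J' \setminus J)$.
\end{lem}
\begin{proof}
Sections of open sets are open, because each instance of (O1) or (O2) for a section is an instance for the original set. Unions of open sets are clearly open, as is the whole space. To check (O2) for an intersection $O \cap O'$, let $U \subset O_k \cap O'_k$ be an open set meeting $Z$. Then $U \cap O_{k+j}$ meets $Z$ for some $j$. This set is open by induction, so it meets $Z \cap O'_{k+j'}$ for some $j'$, and by (O1) we may replace both $j$ and $j'$ by their maximum.

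Finally, let $O \subset S(J')$ be the preimage of an open subset of $S(J)$. It inherits (O1), and it inherits (O2) at the indices in $J$. At the other indices we have $O_{k+j} = O_k$.
\end{proof}

In particular, $S(J)$ is a subspace of $S(J')$. Certain infinite intersections are also open:

\begin{lem}\label{lem:sweet}
Let $O$ and $O^n$ $(n<\omega)$ be open subsets of $S(J)$ such that every element of $O$ belongs to $O^n$ for all but finitely many $n$. Then $O^* = O \cap \bigcap_n O^n$ is open.
\end{lem}
\begin{proof}
We use induction on the height of $J$. Condition (O1) is clear. Fix $i$ and $k$ as in (O2). The section $O^*_k$ is open by the induction hypothesis, so it suffices to show that every open $U \subset O^*_k$ that meets $Z$ also meets some $Z \cap O^*_{k+j}$.

Take $j$ and $l \in Z \cap U \cap O_{k+j}$, and take $m$ such that $l \in O^n_{k+j}$ for all $n \ge m$. By the induction hypothesis,
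\[ U' = U \cap O_{k+j} \cap \bigcap_{n \ge m} O^n_{k+j} \]
is an open neighborhood of $l$. By (O2) for the open set $\bigcap_{n<m} O^n$, the set $U'$ meets $Z \cap \bigcap_{n<m} O^n_{k+j'}$ for some $j' \ge j$. Hence $U$ meets $Z \cap O^*_{k+j'}$.
\end{proof}

A \emph{system} is a pair $(I,Z)$ such that $Z$ is nonempty and is closed in the topology that it determines on $S(I)$. We write $Z(X) = Z \cap S(X)$. By (O1), every restriction of a stem in $Z$ is in $Z$. For initial $J$, let $\PP(J)$ be the poset of nonempty relatively open subsets of $Z(J)$ under inclusion. An open set $O \subset S(J)$ meeting $Z$ will also stand for the condition $O \cap Z$.

\begin{defn}\label{defn:stable}
Let $J \subset J'$ be initial, let $l \in S(J)$, and let $k \in S(J' \setminus J)$. The stem $l \cup k$ is \emph{stable over $J$} if $l$ has an open neighborhood $U \subset S(J)$ such that $l' \cup k \in Z$ for all $l' \in U \cap Z$. We write $J \le J'$ if the elements of $Z(J')$ that are stable over $J$ are dense in $Z(J')$.
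\end{defn}

A stable stem $l \cup k$ need not be in $Z$, but it is if $l \in Z$. For fixed $k$, stability is an open condition on $l$, and it always holds if $k = \emptyset$. The relation $J \le J'$ can be restated as follows:
\begin{equation}\label{eq:le}
\parbox{0.85\textwidth}{for every open $O \subset S(J')$ meeting $Z$ there are $k \in S(J' \setminus J)$ and $U \in \PP(J)$ such that $l \cup k \in O \cap Z$ for all $l \in U$.}
\end{equation}
It follows that $\le$ is transitive. It also follows that if $J \le J'$ then taking preimages under restriction is a complete embedding $\PP(J) \to \PP(J')$, because $U$ is a reduction of $O$. We treat this embedding as an inclusion.

Let $B$ and $B \cup \{i\}$ be initial, with $i \notin B$. We say that $i$ is \emph{free over $B$} if
\[ B \cup \{i\} \le I \quad\text{and}\quad Z(B \cup \{i\}) = \{s \in S(B \cup \{i\}) : s \rest B \in Z\}. \]

\begin{lem}\label{lem:dominating}
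Let $i$ be a dominating index that is free over $B = I_{\prec i}$. Let $\dot{d}$ name the union of all $t$ such that the condition $\{s : t \subset t^s_i\}$ is in the generic filter on $\PP(I)$.
\begin{enumerate}
\item\label{d:cohen} It is forced that $\dot{d} \in \omega^\omega$ and that $\dot{d} \bmod 2$ is a Cohen real over $V^{\PP(B)}$. No condition in $\PP(B)$ rules out any initial segment for $\dot{d}$.
\item\label{d:strong} Let $O$ and $W^{n,j}$ $(n,j<\omega)$ be open subsets of $S(I)$ such that $O$ meets $Z$, all stems in $O$ have $i$ in their domain, and $W^{n,j}$ increases with $j$. Assume that
\[ Z \cap O_k \subset \cl\Big(Z \cap \bigcup_j W^{n,j}_k\Big) \quad\text{for all $n<\omega$ and $k \in S(I \setminus B)$.} \]
Then $O$ forces that $W^{n,\dot{d}(n)}$ is in the generic filter for all but finitely many $n$.
\item\label{d:dom} It is forced that $\dot{d}$ is a dominating real over $V^{\PP(B)}$.
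\end{enumerate}
\end{lem}
\begin{proof}
\eqref{d:cohen}: We may assume that $I = B \cup \{i\}$. Let $k(u)$ be the stem that assigns $(u,u)$ to $i$. By freeness $l \cup k(u) \in Z$ for all $l \in Z(B)$ and all $u$, which gives the last assertion. Given a condition $O$, by (O1) there is a $u$ such that $O_{k(u)}$ meets $Z$. Let $U \subset O_{k(u)}$ be any condition in $\PP(B)$ and let $e \in 2^{<\omega}$ be any extension of $u \bmod 2$. Applying (O2) and (O1) once for each new digit, we obtain $u' \supset u$ such that $u' \bmod 2 = e$ and $U$ meets $O_{k(u')}$. The first assertion follows by genericity.

\eqref{d:strong}: For $n<\omega$ define
\[ Q^n = \{s \in O : |u^s_i| > n \text{ and } s \in W^{n,u^s_i(n)}\}, \qquad O^n = Q^n \cup \{s \in O : |u^s_i| \le n\}. \]
The set $Q^n$ is open, being the union over $j$ of the open sets $O \cap W^{n,j} \cap \{s : u^s_i(n) \ge j\}$. We claim that $O^n$ is open. It satisfies (O1), and we verify (O2) at an index $i'$ by induction on $i'$, writing $+$ for $+_{i'}$. Fix $k$. The section $O^n_k$ is open by the induction hypothesis. Let $U \subset O^n_k$ be an open set meeting $Z$, and take $j$ and $l \in Z \cap U \cap O_{k+j}$.

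If the sequence $u_i$ of the stem $l \cup (k+j)$ has length at most $n$, then $l \in O^n_{k+j}$ as desired. If $l \cup k \in Q^n$, then we apply (O2) to $Q^n$. In the remaining case $i' = i$ and $|u^k_i| = n$. By our assumption applied to $k+j$, the set $Z \cap U \cap O_{k+j}$ meets $W^{n,j'}_{k+j}$ for some $j' \ge j$, and every point of the intersection is in $O^n_{k+j'}$. This proves the claim.

Every $s \in O$ belongs to $O^n$ for all $n \ge |u^s_i|$. So by Lemma \ref{lem:sweet} the sets $\bigcap_{n \ge m} O^n$ for $m<\omega$ are open, and they cover $O$. If $s \in O^n$ and $t \subset t^s_i$ has length greater than $n$, then $s \in W^{n,t(n)}$. The conclusion follows.

\eqref{d:dom}: Given a $\PP(B)$-name $\dot{f}$ for an element of $\omega^\omega$, apply \eqref{d:strong} to the set $O = \{s : i \in \dom(s)\}$, which is dense in $Z$, letting $W^{n,j}$ be the preimage of the union of the open subsets of $S(B)$ that force $\dot{f}(n) \le j$.
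\end{proof}

The sets $W^{n,j}$ may depend on indices outside $B$. Thus $\dot{d}$ also dominates certain reals that are not added by its predecessors. This will be essential in Lemma \ref{lem:core}.

\section{Construction of the poset}\label{sec:construction}

Fix $\kappa$ as in Theorem \ref{thm:forcing}. For $\xi \le \kappa$ we will define a system $(I_\xi,Z_\xi)$ and a free group $\Gamma_\xi$ acting on it by automorphisms. For $\zeta < \xi$, the set $I_\zeta$ will be initial in $I_\xi$, with
\[ Z_\xi(I_\zeta) = Z_\zeta \quad\text{and}\quad I_\zeta \le I_\xi, \]
and the action of $\Gamma_\xi$ will extend that of its subgroup $\Gamma_\zeta$. So we may omit the subscript from $Z$.

We begin with $I_0 = \emptyset$, $Z_0 = \{\emptyset\}$, and the trivial group. At a limit $\xi$ we take unions. The complement of $Z_\xi$ is then the union of the preimages of the earlier complements, so $Z_\xi$ is closed, and $I_\zeta \le I_\xi$ holds because stems are finite. The passage from $\xi$ to $\xi+1$, which we call \emph{stage $\xi$}, has one of three types.

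\subsection*{Dominating stages}
Add one dominating index $a_\xi$ above all of $I_\xi$ and let $Z_{\xi+1} = \{s : s \rest I_\xi \in Z_\xi\}$. The group is unchanged and fixes $a_\xi$. The index $a_\xi$ is free over $I_\xi$, and we let $\dot{d}_\xi$ name the real given by Lemma \ref{lem:dominating}.

\subsection*{Naming stages}
A \emph{code} on $I_\xi$ is a family $\langle U_e : e \in 2^{<\omega} \rangle$ of open subsets of $S(I_\xi)$ such that $U_\emptyset = S(I_\xi)$, and for every $e$ the sets $U_{e0}$ and $U_{e1}$ are subsets of $U_e$ whose traces on $Z$ are disjoint and have dense union in $Z \cap U_e$. It determines a name $\dot{c}$ for an element of $2^\omega$, with $U_e$ forcing $e \subset \dot{c}$. Taking preimages turns it into a code on any later $I_{\xi'}$.

The parameter of a naming stage is a code. Add distinct binary indices $g a_\xi$ for $g \in \Gamma_\xi$, on which $\Gamma_{\xi+1} = \Gamma_\xi$ acts by left multiplication. For a stem $k$ on the new indices let
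\[ [k] = Z_\xi \cap \bigcap_{g a_\xi \in \dom(k)} g U_{k(g a_\xi)}, \]
and define
\[ Z_{\xi+1} = \{l \cup k : l \in \cl [k]\}. \]
The complement of this set satisfies (O1). It satisfies (O2) because all its sections in $S(I_\xi)$ are open. Clearly $Z_{\xi+1}$ is invariant under the group and $Z_{\xi+1}(I_\xi) = Z_\xi$. Moreover,
\begin{equation}\label{eq:naming}
D \le I_{\xi+1} \quad\text{whenever}\quad I_\xi \subset D \subset I_{\xi+1}.
\end{equation}
Indeed, the stems $l \cup k$ with $l \in [k]$ are dense in $Z_{\xi+1}$, and they are stable over $D$: if $k_1$ is the part of $k$ outside $D$, and $l' \cup k' \in Z(D)$ satisfies the open condition $l' \in [k_1]$, then $l' \in [k_1] \cap \cl[k'] \subset \cl[k' \cup k_1]$. These stems remain dense if we require $k(a_\xi)$ to exceed a given length. Hence $\dot{c}$ is forced to equal the \emph{real at $a_\xi$}, meaning the union of all $e$ such that $\{s : e \subset s(a_\xi)\}$ is in the generic filter.

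\subsection*{Amalgamation stages}
The parameter is a triple $(\eta,\alpha,\beta)$ such that $\alpha$ and $\beta$ are naming stages between $\eta$ and $\xi$, and $a_\alpha$ and $a_\beta$ are both free over $I_\eta$ in the system $I_\xi$. The map
\[ \phi : I_\eta \cup \{a_\alpha\} \to I_\eta \cup \{a_\beta\} \]
that fixes $I_\eta$ pointwise and sends $a_\alpha$ to $a_\beta$ is then an isomorphism of systems.

Let $\Gamma_{\xi+1}$ be the free product of $\Gamma_\xi$ with an infinite cyclic group generated by a new element $\tau_\xi$. Let $\TT$ be the graph whose vertices are the cosets $g\Gamma_\xi$, with an edge from $g\Gamma_\xi$ to $g\tau_\xi\Gamma_\xi$ for each $g \in \Gamma_{\xi+1}$. It is a tree by the normal form theorem for free products (see Serre \cite{Se}). At each vertex $v = g\Gamma_\xi$ place a copy $(I_v,Z_v) = (gI_\xi,gZ_\xi)$ of our system, where $(gh)i = g(hi)$ for $h \in \Gamma_\xi$. Form $I_{\xi+1}$ by gluing $g\tau_\xi i$ to $g\phi(i)$ for all $g \in \Gamma_{\xi+1}$ and $i \in \dom(\phi)$. We identify $I_\xi$ with the copy at the vertex $v_0 = \Gamma_\xi$. Then $\Gamma_{\xi+1}$ acts on $I_{\xi+1}$, and $\tau_\xi$ extends $\phi$.

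Because we glue along isomorphisms of initial subsystems and $\TT$ is a tree, $I_{\xi+1}$ is an index set in which each $I_v$ is initial. The vertices whose copies contain a given index form a subtree, and the sets $Z_v$ agree on overlaps. Each $I_{\prec i}$ lies within one copy, so the sets $Z_v$ already determine a topology on $S(I_{\xi+1})$.

Given a vertex $v$ as root, for $w \ne v$ let $J_w$ be the intersection of $I_w$ with the next copy in the direction of $v$. Then $J_w \le I_w$, and the sets $I_w \setminus J_w$ partition $I_{\xi+1} \setminus I_v$. Call a stem $s$ \emph{$v$-rooted} if
\[ s \rest I_v \in Z_v \quad\text{and}\quad s \rest I_w \text{ is stable over } J_w \text{ for all } w \ne v. \]
By induction on the distance from $v$, this implies $s \rest I_w \in Z_w$ for all $w$. We define $Z_{\xi+1}$ to be the closure of the set of $v$-rooted stems. For a subtree $F \subset \TT$ let $I_F = \bigcup_{w \in F} I_w$.

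\begin{lem}\label{lem:tree}
The set $Z_{\xi+1}$ does not depend on $v$, so it is invariant under $\Gamma_{\xi+1}$. We have $Z_{\xi+1}(I_v) = Z_v$ for every vertex $v$, and $I_F \le I_{F'}$ for all nonempty subtrees $F \subset F'$.
\end{lem}
\begin{proof}
We start with an observation. Let $v \in F$ and let $l \cup k$ be $v$-rooted, where $l$ is the part on $I_F$. Then for all $l'$ in some neighborhood of $l$ in $S(I_F)$, the stem $l' \cup k$ satisfies the stability requirement at every $w \notin F$. This is because $I_w \setminus J_w$ is disjoint from $I_F$, so each of these requirements is an open condition on $l'$, and all but finitely many of them are trivial.

Now let $w$ be adjacent to $v$ and let $O$ be a neighborhood of a $v$-rooted stem $l \cup k$ with $l \in Z_v$. By the observation for $F = \{v\}$ and the fact that $I_v \cap I_w \le I_v$, there is a $v$-rooted stem $l' \cup k \in O$ such that $l'$ is stable over $I_v \cap I_w$. This stem is also $w$-rooted. Because $\TT$ is connected, the closure is independent of the root.

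Every element of $Z_v$ is $v$-rooted, and restriction to $I_v$ maps $Z_{\xi+1}$ into the closed set $Z_v$ by continuity. So $Z_{\xi+1}(I_v) = Z_v$. Similarly, if $v \in F$ then restriction to $I_F$ preserves being $v$-rooted, so the $v$-rooted stems on $I_F$ are dense in $Z(I_F)$.

It remains to see that a $v$-rooted stem $l \cup k$ on $I_{F'}$ is stable over $I_F$. Let $U$ be an open neighborhood of $l$ as in the observation. If $l' \in U$ is $v$-rooted then so is $l' \cup k$. By density and continuity, $l' \cup k \in Z$ for all $l' \in U \cap Z$.
\end{proof}

\subsection*{Supports and bookkeeping}
For a set $A$ of stages, let $\Gamma^A$ be the group generated by the elements $\tau_\xi$ with $\xi \in A$, and let
\[ I^A = \{g a_\xi : g \in \Gamma^A \text{ and } \xi \in A \text{ is a dominating or naming stage}\}. \]
For an ordinal $\xi$ we have $I^\xi = I_\xi$. We say that $A$ \emph{supports} a set $O$ of stems if $s \in O \iff s \rest I^A \in O$. Thus $O$ is countably supported if and only if membership in $O$ depends on only countably many indices. A set supports a code if it supports each $U_e$.

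We will use only countably supported codes. For a naming stage $\xi$, fix a countable set $\supp(\xi) \subset \xi$ supporting its code. For an amalgamation stage let $\supp(\xi) = \{\eta,\alpha,\beta\}$, and for a dominating stage let $\supp(\xi) = \emptyset$. Call $A \subset \kappa$ \emph{hereditary} if $\supp(\xi) \subset A$ for all $\xi \in A$. Ordinals are hereditary, unions of hereditary sets are hereditary, and every countable subset of $\kappa$ is contained in a countable hereditary set.

Fewer than $\kappa$ parameters are available at each stage, and a parameter that is available at one stage is available at all later ones. By the usual bookkeeping we can therefore arrange that
\begin{itemize}
\item there are unboundedly many dominating stages;
\item every countably supported code on any $I_\xi$ with $\xi<\kappa$ is used at unboundedly many naming stages;
\item every triple that becomes available is used at some amalgamation stage.
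\end{itemize}
From now on we write $I = I_\kappa$, $\PP_\xi = \PP(I_\xi)$, and $\PP = \PP_\kappa$.

\section{Restriction to hereditary sets}\label{sec:restriction}

Fix a hereditary set $A$, and write
\[ C = I^A, \qquad C_\xi = I^{A \cap \xi}, \qquad \Delta_\xi = \Gamma^{A \cap \xi}, \qquad \pi(s) = s \rest C. \]
The set $C$ is usually not initial. We regard it as an index set in its own right, and for initial $D \subset I$ we give $S(C \cap D)$ the topology obtained by applying Definition \ref{defn:open} to $C$ and $Z(C)$. This need not be the subspace topology. We write $\cl_C$ for its closure operator, and stability of a stem on $C$ over a set $C \cap D$ refers to this topology.

We first organize the indices outside $C$. Define
\[ D_\xi = C_{\xi+1} \cup \bigcup_{g \in \Delta_{\xi+1}} g I_\xi. \]
If $\xi \notin A$ then $D_\xi = I_\xi$. If $\xi \in A$ is a dominating or naming stage then $D_\xi = I_\xi \cup \Delta_\xi a_\xi$. If $\xi \in A$ is an amalgamation stage then $D_\xi = I_{\TT^A}$, where $\TT^A$ is the subtree of $\TT$ whose vertices and edges come from elements of $\Delta_{\xi+1}$. In all cases $D_\xi \le I_{\xi+1}$, by \eqref{eq:naming} and Lemma \ref{lem:tree}.

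A \emph{layer of $I_\xi$} is a nonempty set $K = g(I_{\zeta+1} \setminus D_\zeta)$ together with its \emph{base} $K^- = gD_\zeta$, where $\zeta<\xi$ and $g \in \Delta_\xi$.

\begin{lem}\label{lem:layers}
The layers of $I_\xi$ partition $I_\xi \setminus C_\xi$, and each has a unique base. For $\zeta<\xi$ we have $C_\xi \cap I_\zeta = C_\zeta$, and the layers of $I_\xi$ that meet $I_\zeta$ are the layers of $I_\zeta$.
\end{lem}
\begin{proof}
We use induction, the limit case being clear. Unless $\xi$ is an amalgamation stage in $A$, we have $\Delta_{\xi+1} = \Delta_\xi$ and $C_{\xi+1} \setminus C_\xi = D_\xi \setminus I_\xi$, and the only possible new layer is $I_{\xi+1} \setminus D_\xi$.

Let $\xi \in A$ be an amalgamation stage. Because $\Delta_{\xi+1} \cap \Gamma_\xi = \Delta_\xi$, each copy $gI_\xi$ with $g \in \Delta_{\xi+1}$ carries well-defined copies of $C_\xi$ and of the layers of $I_\xi$. Because $A$ is hereditary, $a_\alpha$ and $a_\beta$ are in $C_\xi$. So a layer of $I_\xi$ meeting the domain or range of $\phi$ lies in $I_\eta$ along with its base, and $\phi$ preserves membership in $C_\xi$, layers, and bases. Hence the copies agree along each edge of $\TT^A$, and therefore on all overlaps. The only other possible layer is $I_{\xi+1} \setminus D_\xi$, which is invariant under $\Delta_{\xi+1}$.
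\end{proof}

The proof also shows that at an amalgamation stage $\xi \in A$, the index set $C_{\xi+1}$ arises from $C_\xi$, $\Delta_\xi$, and $\phi \rest C_\xi$ by the gluing construction of Section \ref{sec:construction}, with $\TT^A$ as its tree.

An initial set is \emph{saturated} if it contains $K \cup K^-$ for every layer $K$ that it meets. The sets $I_\xi$ and $D_\xi$ are saturated, and saturation is preserved by unions, intersections, and the action of $\Gamma^A$. A stem $s$ is \emph{settled at $K$} if $s \rest (K \cup K^-)$ is stable over $K^-$, and it is \emph{settled} if it is settled at every layer. Let $\FF$ be the set of settled stems.

A stem is settled at every layer that misses its domain. So all stems on $C$ are settled, and the restriction of a settled stem to a saturated set is settled. Because stability is an open condition on the base, we also have:
\begin{equation}\label{eq:settled}
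\parbox{0.85\textwidth}{every settled stem $s$ has a neighborhood in which each stem $s'$ is settled at every layer $K$ such that $s' \rest K = s \rest K$.}
\end{equation}

\begin{prop}\label{prop:restriction}
The following statements hold for every saturated set $D$.
\begin{enumerate}
\item[(R1)] The map $\pi : S(D) \to S(C \cap D)$ is continuous.
\item[(R2)] If $O \subset S(D)$ is open then $\pi[O \cap \FF]$ is open in $S(C \cap D)$.
\item[(R3)] If $s \in S(D)$ is settled and $\pi(s) \in Z$ then $s \in Z$.
\item[(R4)] The settled elements of $Z(D)$ are dense in $Z(D)$.
\end{enumerate}
\end{prop}
\begin{proof}
We first record a consequence of these statements.

\begin{claim*}
Assume that $J \subset D$ are saturated and both satisfy (R1)--(R4).
\begin{enumerate}
\item[(a)] If $s \in S(D)$ is settled and $\pi(s)$ is stable over $C \cap J$, then $s$ is stable over $J$.
\item[(b)] If $J \le D$, then every open $O \subset S(D)$ meeting $Z$ contains a settled $s \in Z$ such that $\pi(s)$ is stable over $C \cap J$.
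\end{enumerate}
\end{claim*}

For (a), write $s = l \cup k$ with $l = s \rest J$. By (R1) and \eqref{eq:settled}, $l$ has an open neighborhood $W$ such that for every settled $l' \in W \cap Z$ the stem $l' \cup k$ is settled and $\pi(l' \cup k) \in Z$. By (R3) we have $l' \cup k \in Z$ for these $l'$. By (R4) and continuity the same holds for all $l' \in W \cap Z$.

For (b), the set $U = \pi[O \cap \FF]$ is open and meets $Z$. Applying \eqref{eq:le} to $\pi^{-1}[U]$, we obtain $k$ and an open $W \subset S(J)$ meeting $Z$ such that $l \cup k \in Z \cap \pi^{-1}[U]$ for all $l \in W \cap Z$. The set $W' = \pi[W \cap \FF]$ is open and meets $Z$, and by (R3) we have $r \cup \pi(k) \in Z \cap U$ for all $r \in W' \cap Z$. Any such stem $r \cup \pi(k)$ is stable over $C \cap J$. It equals $\pi(s)$ for some settled $s \in O$, and $s \in Z$ by (R3). This proves the claim.

We now prove the proposition for saturated $D \subset I_\xi$ by induction on $\xi$. If $i \in C \cap D$ is dominating, then $I_{\prec i} = gI_\zeta$ for some $\zeta<\xi$ and $g \in \Gamma^A$. The automorphism $g$ preserves $C$ and the layers, so $I_{\prec i}$ is saturated and satisfies (R1)--(R4). In the next two paragraphs these statements are applied only to $I_{\prec i}$.

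\emph{Proof of \textup{(R1)}.} Let $U \subset S(C \cap D)$ be open and let $O = \pi^{-1}[U]$. Condition (O1) is clear, and so is (O2) at indices outside $C$. Fix $i \in C$ and $k$ as in (O2). The section $O_k = \pi^{-1}[U_{\pi(k)}]$ is open by (R1). Let $W \subset O_k$ be an open set meeting $Z$. By (R2) and (R4) the set $\pi[W \cap \FF]$ is open and meets $Z \cap U_{\pi(k)}$, so it meets $Z \cap U_{\pi(k)+j}$ for some $j$. By (R3), $W$ meets $Z \cap O_{k+j}$.

\emph{Proof of \textup{(R2)}.} Let $U = \pi[O \cap \FF]$, let $s \in O \cap \FF$, and let $O' \subset O$ be an open neighborhood of $s$ as in \eqref{eq:settled}. If $r \in S(C \cap D)$ refines $\pi(s)$, then $r \cup (s \rest (D \setminus C))$ is in $O' \cap \FF$. This gives (O1). For (O2), let $i \in C \cap \dom(s)$ be dominating and write $s = l \cup k$ with $l = s \rest I_{\prec i}$. Suppose that $\pi(l) \in Z$ and that $W$ is an open neighborhood of $\pi(l)$. Then $l \in Z$ by (R3). By (R1), (O2) for $O'$, and (R4), there are $j$ and a settled stem
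\[ l' \in Z \cap \pi^{-1}[W] \cap O'_{k+j}. \]
The stem $l' \cup (k+j)$ is settled at the layers meeting $I_{\prec i}$ because $l'$ is, and at the other layers by the choice of $O'$. Therefore $\pi(l') \in Z \cap W \cap U_{\pi(k)+j}$, as required.

\emph{Proof of \textup{(R3)} and \textup{(R4)}.} These statements pass to saturated subsets, so we need only prove them for the sets $I_\xi$. The case $\xi = 0$ and the limit case are immediate. At a successor $\xi+1$, they pass from $D_\xi$ to $I_{\xi+1}$: for (R3) because a settled stem on $I_{\xi+1}$ is stable over $D_\xi$, and for (R4) by choosing $l$ to be settled in \eqref{eq:le}. So assume that they hold for $I_\xi$. We prove them for $D_\xi$. This is immediate if $\xi \notin A$ or $\xi$ is a dominating stage.

Let $\xi \in A$ be a naming stage and let $k$ be a stem on $\Delta_\xi a_\xi$. Because $A$ is hereditary, $[k]$ is the trace on $Z$ of an open set supported by $A$. For settled $l \in S(I_\xi)$ it follows that
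\begin{equation}\label{eq:small-naming}
l \cup k \in Z \iff l \in \cl[k] \iff \pi(l) \in \cl_C\big([k] \cap S(C)\big),
\end{equation}
using (R1) from left to right and (R2) and (R3) from right to left. Applying this to both $l$ and $\pi(l)$ gives (R3) for $D_\xi$. An open set meeting $Z(D_\xi)$ has a section at some $k$ that meets $[k]$, and this intersection contains a settled stem. This gives (R4).

Finally, let $\xi \in A$ be an amalgamation stage, and take $v_0$ as root. Each copy $I_v$ with $v \in \TT^A$ satisfies (R1)--(R4), as do its saturated subsets. Let $R$ be the set of stems on $C_{\xi+1}$ that are rooted in the sense of $C$. That is, $r \in R$ if $r \rest I_{v_0} \in Z$ and $r \rest I_v$ is stable over $C \cap J_v$ for all other $v \in \TT^A$. By (R3) for $I_{v_0}$ and part (a) of the claim, every settled $s \in S(D_\xi)$ with $\pi(s) \in R$ is $v_0$-rooted. By (R2) for $D_\xi$, it follows that
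\begin{equation}\label{eq:lift}
\text{if $s \in S(D_\xi)$ is settled and $\pi(s) \in \cl_C R$, then $s \in Z$.}
\end{equation}

Next we show that every open set $O$ meeting $Z(D_\xi)$ contains a settled $s$ with $\pi(s) \in R$. It suffices to prove this with $I_F$ in place of $D_\xi$, for finite subtrees $F \subset \TT^A$ containing $v_0$. We use induction on $|F|$. If $F = \{v_0\}$ it is (R4). Otherwise let $v \ne v_0$ be a leaf of $F$ and let $F' = F \setminus \{v\}$. We have $J_v \le I_v \le I_F$, so by \eqref{eq:le} and part (b) of the claim there is an $s \in O \cap Z$ such that $s \rest I_v$ is settled and $\pi(s \rest I_v)$ is stable over $C \cap J_v$. Write $s = l \cup k$ with $l = s \rest I_{F'}$. By (R1) and \eqref{eq:settled}, all $l'$ in some neighborhood of $l$ have the following properties:
\begin{itemize}
\item $l' \cup k \in O$;
\item $l' \cup k$ is settled at every layer contained in $I_v \setminus J_v$;
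\item $\pi((l' \cup k) \rest I_v)$ is stable over $C \cap J_v$.
\end{itemize}
By the induction hypothesis this neighborhood contains a settled $l'$ with $\pi(l') \in R$, and then $l' \cup k$ is as desired.

Together with \eqref{eq:lift}, this proves (R4) for $D_\xi$. By (R1) it also shows that $\pi[Z(D_\xi)] \subset \cl_C R$. So \eqref{eq:lift} yields (R3), along with the equality
\begin{equation}\label{eq:small-tree}
Z(C_{\xi+1}) = \cl_C R. \qedhere
\end{equation}
\end{proof}

Let $\PP^A$ be the poset of nonempty open subsets of $Z(C)$ in the topology of $S(C)$. To compare these posets for different $A$, note that a stem on $I^A$ has a finite \emph{description over $A$}, in which each index is written as $g a_\xi$ with $\xi \in A$ and $g$ a word in the generators of $\Gamma^A$. The \emph{diagram} of a code over a set $B$ supporting it is the set of pairs $(e,\sigma)$ such that $\sigma$ is a description over $B$ of an element of $U_e$. An order isomorphism $h : A \to A'$ of hereditary sets acts on descriptions by renaming ordinals. Call $h$ a \emph{similarity} if for every $\xi \in A$ the stages $\xi$ and $h(\xi)$ have the same type, $h[\supp(\xi)] = \supp(h(\xi))$, and $h$ carries the parameter of $\xi$ (its triple, or the diagram of its code over $\supp(\xi)$) to that of $h(\xi)$.

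\begin{cor}\label{cor:restriction}
Taking preimages under $\pi$ is a complete embedding $\PP^A \to \PP$, whose range consists of the conditions given by open sets supported by $A$. Every similarity $h : A \to A'$ induces an isomorphism $\PP^A \to \PP^{A'}$ through the map $g a_\xi \mapsto h(g) a_{h(\xi)}$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:restriction}, the map $\pi : Z \to Z(C)$ is a continuous surjection and $Z \cap \pi[O \cap \FF]$ is a reduction of the condition $O$. If $A$ supports $O$, then $O$ is the preimage of the open set $\pi[O \cap \FF]$.

For the second assertion, the index set $C_\xi$, the set $Z(C_\xi)$, and the action of $\Delta_\xi$ change only at stages in $A$. At such a stage they change by the corresponding operation of Section \ref{sec:construction}, applied to $C_\xi$, $Z(C_\xi)$, and $\Delta_\xi$. This is clear at dominating stages, and at the other stages it follows from \eqref{eq:small-naming}, \eqref{eq:small-tree}, and the remark after Lemma \ref{lem:layers}. So by induction on $\xi \in A$ the given map is a well-defined equivariant isomorphism from $(I^A,Z(I^A))$ to $(I^{A'},Z(I^{A'}))$.
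\end{proof}

\begin{prop}\label{prop:ccc}
For every $\xi \le \kappa$, the countably supported open sets form a base for $S(I_\xi)$, and $\PP_\xi$ is ccc.
\end{prop}
\begin{proof}
We use induction on $\xi$. Below, $N$ is a countable elementary submodel of a large $H_\theta$ containing the construction and $\xi$. We apply the notation of this section to the hereditary set $A = N \cap \xi$, so $C = N \cap I_\xi$ and $S(C) \subset N$.

Let $O$ be an open neighborhood of $s$ and choose $N$ to contain $O$ and $s$. The set $O^* = \{r : \pi(r) \in O\}$ is countably supported and $s \in O^* \subset O$. We show that it is open. Only (O2) at an index $i \in C$ needs checking. Given $k$, let $W = \bigcup_j O_{\pi(k)+j}$, which is in $N$. Then
\[ Z \cap O^*_k \subset Z \cap O_{\pi(k)} \subset \cl(Z \cap W) \quad\text{and}\quad \bigcup_j O^*_{k+j} = \pi^{-1}[W]. \]
The system on $I_{\prec i}$ is isomorphic to $I_\zeta$ for some $\zeta<\xi$. By the induction hypothesis, $N$ contains a countable family of countably supported open subsets of $W$ whose union has dense trace on $Z \cap W$. Each member of this family is in $N$, so it depends only on indices in $C$ and is contained in $\pi^{-1}[W]$. Condition (O2) follows.

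Now let $O^\alpha$ $(\alpha<\omega_1)$ be countably supported open sets meeting $Z$. Choose $N$ to contain this sequence and let $\delta = N \cap \omega_1$. By (R4) there is a settled $s \in Z \cap O^\delta$. Because $s$ refines $\pi(s)$, we have $\pi(s) \in \cl(Z \cap O^\delta)$. Because $\pi(s) \in N$, elementarity gives $\alpha<\delta$ with $\pi(s) \in \cl(Z \cap O^\alpha)$. By (R1) and (R2), the set $\pi^{-1}[\pi[O^\delta \cap \FF]]$ is a neighborhood of $\pi(s)$, so it contains some $s' \in Z \cap O^\alpha$. Take a settled $s'' \in O^\delta$ with $\pi(s'') = \pi(s')$. Then $s'' \in Z$ by (R3), and $s'' \in O^\alpha$ because $A$ supports $O^\alpha$. So $O^\alpha$ and $O^\delta$ are compatible.
\end{proof}

\section{Cohen reals and the Baire property}\label{sec:cohen}

Let $G \subset \PP$ be a $V$-generic filter and let $G_\xi = G \cap \PP_\xi$. By Proposition \ref{prop:ccc} and our assumption on $\kappa$, the poset $\PP$ has a dense subset of cardinality $\kappa$ contained in $\bigcup_{\xi<\kappa} \PP_\xi$, and every name for an element of $2^\omega$ is equivalent to one given by a countably supported code. For $\xi<\kappa$ the model $V[G_\xi]$ has fewer than $\kappa$ reals, and every sequence of fewer than $\kappa$ ordinals in $V[G]$ belongs to one of these models.

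By Lemma \ref{lem:dominating}, $V[G]$ has Cohen and dominating reals over each $V[G_\xi]$ with $\xi < \kappa$. The theorem of Miller and Truss that $\addM = \min(\mathfrak{b},\mathrm{cov}(\mathcal{M}))$ (see \cite[Section 2.2]{BJ}) therefore gives
\begin{equation}\label{eq:add}
V[G] \models \addM = 2^\omega = \kappa.
\end{equation}
In particular, the Cohen reals over each such $V[G_\xi]$ form a comeager set.

Fix a dominating stage $\eta$. Let $\mathcal{C}_\eta$ be the collection of names $\dot{c}$ for elements of $2^\omega$ such that $\dot{c}$ is forced to be Cohen over $V[G_{\eta+1}]$, and no condition in $\PP_\eta$ forces $e \not\subset \dot{c}$ for any $e \in 2^{<\omega}$. The following lemma shows that we can amalgamate over all of these names.

\begin{lem}\label{lem:core}
If $\alpha>\eta$ is a naming stage whose code determines a name $\dot{c} \in \mathcal{C}_\eta$, then $a_\alpha$ is free over $I_\eta$ in the system $I_{\alpha+1}$.
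\end{lem}
\begin{proof}
Write $B = I_\eta$ and $[e] = Z \cap U_e$, where $\langle U_e : e \in 2^{<\omega}\rangle$ is the code.

\begin{claim*}
For every open $O \subset S(I_\alpha)$ meeting $Z$ there are $k \in S(I_\alpha \setminus B)$, $e \in 2^{<\omega}$, and $U \in \PP_\eta$ such that $l \cup k \in O \cap \cl[e']$ for all $l \in U$ and all $e' \supset e$.
\end{claim*}

Suppose that $O$ is a counterexample. Shrinking it, we may assume that it depends only on a countable set $X$ of indices and that all its elements have $a_\eta$ in their domain. For $k \in S(X \setminus B)$, let $\dot{E}_k$ be a $\PP_\eta$-name for the set of all $e$ such that, for some $U \in G_\eta$, no $l \in U$ satisfies $l \cup k \in O \cap \cl[e]$.

This set is forced to be closed under extension, and it is forced to be dense. To see this, let $U$ and $e$ be given. If $U$ misses $O_k$ then it forces $e \in \dot{E}_k$. Otherwise, because the claim fails, there is an $e' \supset e$ for which the open set $\{l \in U \cap O_k : l \cup k \notin \cl[e']\}$ is nonempty, and this condition forces $e' \in \dot{E}_k$.

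There are only countably many such $k$. So there is a $\PP_\eta$-name $\dot{y}$ for an element of $2^\omega$ such that every finite modification of $\dot{y}$ has an initial segment in every $\dot{E}_k$. Let $W^{n,j}$ be the union of all open subsets of $S(I_\alpha)$ that either miss $Z$ or force
\[ \dot{c} \rest [n,j) \ne \dot{y} \rest [n,j). \]

We verify the hypothesis of Lemma \ref{lem:dominating}\eqref{d:strong} for the index $a_\eta$. Let $n<\omega$, let $k \in S(I_\alpha \setminus B)$, and let $U \subset O_k$ be a condition in $\PP_\eta$. Put $k_0 = k \rest X$, so $O_{k_0} = O_k$. By the choice of $\dot{y}$, after shrinking $U$ we can find $j>n$ and $z \in 2^j$ such that $U$ forces $z \subset \dot{y}$, and $l \cup k_0 \notin \cl[e]$ whenever $l \in U$ and $e \in 2^j$ agrees with $z$ on $[n,j)$. Write $U = Z \cap \hat{U}$ with $\hat{U}$ open in $S(B)$, and consider the open set
\[ \{s \in S(I_\alpha) : s \rest B \in \hat{U}\} \setminus \bigcup \{\cl[e] : e \in 2^j \text{ agrees with } z \text{ on } [n,j)\}. \]
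It is contained in $W^{n,j}$. For $l \in U$ it contains $l \cup k_0$, and hence it contains $l \cup k$ by (O1). So $U \subset W^{n,j}_k$, as required.

By Lemma \ref{lem:dominating}\eqref{d:strong}, $O$ forces that $\dot{c}$ differs from $\dot{y}$ on $[n,\dot{d}_\eta(n))$ for all but finitely many $n$. The reals with this property form a meager set coded in $V[G_{\eta+1}]$. This contradicts $\dot{c} \in \mathcal{C}_\eta$ and proves the claim.

Let $J = B \cup \{a_\alpha\}$ and $D = I_\alpha \cup \{a_\alpha\}$, and write $\bar{e}$ for the stem assigning $e$ to $a_\alpha$. Let $O \subset S(D)$ be an open set meeting $Z$. Then $O_{\bar{e}_0}$ meets $[e_0]$ for some $e_0$. Apply the claim to $O_{\bar{e}_0} \cap U_{e_0}$ to obtain $k$, $e$, and $U$. For every $e' \supset e$ the set $[e']$ meets $[e_0]$, so $e_0 \subset e$. Hence
\[ l \cup \bar{e}' \cup k \in O \cap Z \quad\text{for all $l \in U$ and $e' \supset e$.} \]
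These stems $l \cup \bar{e}'$ form a nonempty open subset of $Z(J)$. So $J \le D$ by \eqref{eq:le}, and $D \le I_{\alpha+1}$ by \eqref{eq:naming}.

Finally, let $l \in Z(B)$ and $e \in 2^{<\omega}$. By (O1), every open neighborhood of $l$ in $S(I_\alpha)$ contains the preimage of its own trace on $S(B)$. This preimage meets $[e]$ because no condition in $\PP_\eta$ forces $e \not\subset \dot{c}$. So $l \in \cl[e]$, which means that $l \cup \bar{e} \in Z$.
\end{proof}

\begin{prop}\label{prop:BP}
In $V[G]$, every set of reals definable from a parameter in $V[G_\eta]$ has the Baire property.
\end{prop}
\begin{proof}
Any two names in $\mathcal{C}_\eta$ are, up to equivalence, used at naming stages $\alpha,\beta>\eta$. By Lemma \ref{lem:core}, the triple $(\eta,\alpha,\beta)$ is used at some stage $\xi$. Then $\tau_\xi$ induces an automorphism of $\PP$ that fixes $\PP_\eta$ pointwise and carries the real at $a_\alpha$ to the real at $a_\beta$. So it carries the first name to one equivalent to the second.

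Let $\varphi(x)$ be a formula with a $\PP_\eta$-name as its parameter. For $U \in \PP_\eta$ and $e \in 2^{<\omega}$, write $(U,e) \vdash \varphi$ if
\[ U \Vdash_{\PP} \big(e \subset \dot{c} \implies \varphi(\dot{c})\big) \]
for some $\dot{c} \in \mathcal{C}_\eta$. By the previous paragraph, this then holds for all $\dot{c} \in \mathcal{C}_\eta$.

First we show that every $x \in V[G]$ that is Cohen over $V[G_{\eta+1}]$ is the value of a name in $\mathcal{C}_\eta$. Take a name $\dot{x}$ for $x$ that is forced to be Cohen over $V[G_{\eta+1}]$. Given a countably supported condition $O$, take a dominating stage $\zeta>\eta$ with $O \in \PP_\zeta$ and let $\dot{z} = \dot{d}_\zeta \bmod 2$. Let $\dot{c}$ name $\dot{x}$ if $\dot{z}(0) = 0$, and the real $n \mapsto \dot{z}(n+1)$ otherwise. By Lemma \ref{lem:dominating}\eqref{d:cohen}, we have $\dot{c} \in \mathcal{C}_\eta$ and some extension of $O$ forces $\dot{c} = \dot{x}$. The assertion follows by genericity.

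Next we show that every pair $(U,e)$ has an extension $(U',e')$ such that $(U',e') \vdash \varphi$ or $(U',e') \vdash \neg\varphi$. We may assume that $e \ne \emptyset$ and that the second alternative fails for all extensions. Take $\dot{c} \in \mathcal{C}_\eta$. Let $\dot{c}'$ name the result of changing the first digit of $\dot{c}$ if
\[ U \in G_\eta \text{ and } e \subset \dot{c} \text{ and } \neg\varphi(\dot{c}), \]
and let it name $\dot{c}$ otherwise. If $(U',e')$ either extends $(U,e)$ or is incompatible with it, then some extension of $U'$ in $\PP$ forces $e' \subset \dot{c} = \dot{c}'$. In the first case this is because $(U',e') \nvdash \neg\varphi$, and in the second because $\dot{c} \in \mathcal{C}_\eta$. Hence $\dot{c}' \in \mathcal{C}_\eta$, and this name witnesses $(U,e) \vdash \varphi$.

In $V[G]$, let $W_\varphi$ be the set of reals extending some $e$ such that $(U,e) \vdash \varphi$ for some $U \in G_\eta$, and define $W_{\neg\varphi}$ likewise. These sets are open and their union is dense. Every Cohen real over $V[G_{\eta+1}]$ in $W_\varphi$ satisfies $\varphi$, and every one in $W_{\neg\varphi}$ satisfies $\neg\varphi$. So $\{x : \varphi(x)\}$ differs from $W_\varphi$ by a meager set.
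\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:forcing}}\label{sec:main}

It remains to control the universally Baire sets of $V[G]$. The next lemma takes the place of the reflection argument for which Schindler and Wilson \cite[Lemma 5.1]{SW} use a virtually Shelah cardinal.

\begin{lem}\label{lem:limit}
In $V[G]$, for every sequence of reals $\langle x_\gamma : \gamma<\kappa \rangle$ there is an unbounded set $X \subset \kappa$ such that the $\sigma$-ideal
\[ \mathcal{I} = \{B \text{ Borel} : \{\gamma \in X : x_\gamma \in B\} \text{ is bounded in } \kappa\} \]
is ccc.
\end{lem}
\begin{proof}
Work in $V$. Take names $\dot{x}_\gamma$ for the reals, given by codes supported by countable hereditary sets $A_\gamma$. By our assumption on $\kappa$, there is an unbounded $X \subset \kappa$ such that the sets $A_\gamma$ for $\gamma \in X$ form a $\Delta$-system whose root $A_*$ is an initial segment of each of them. When $A_\gamma$ is collapsed to its order type, the types, supports, and parameters of its stages, together with the diagram of the code for $\dot{x}_\gamma$, form a hereditarily countable object. Because $2^\omega<\kappa$, we may assume that this object is the same for all $\gamma \in X$.

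Suppose that a condition $O$ forces that $\mathcal{I}$ is not ccc. We may assume that it forces $\dot{B}_\nu$ $(\nu<\omega_1)$ to be pairwise disjoint Borel sets outside $\mathcal{I}$, and that $O$ and the names for their Borel codes come from $\PP_\zeta$, where $A_* \subset \zeta<\kappa$.

For all sufficiently large $\gamma \in X$ we have $A_\gamma \cap \zeta = A_*$. For any two such ordinals $\gamma$ and $\gamma'$, the order isomorphism $\zeta \cup A_\gamma \to \zeta \cup A_{\gamma'}$ is a similarity. By Corollary \ref{cor:restriction} it induces an isomorphism between complete subposets of $\PP$ that fixes $\PP_\zeta$ pointwise and carries $\dot{x}_\gamma$ to $\dot{x}_{\gamma'}$. Membership in a Borel set is absolute, so for each $\nu$ the truth of the statement
\[ \text{some extension of $O$ forces $\dot{x}_\gamma \in \dot{B}_\nu$} \]
is the same for all such $\gamma$. The statement is true, because $O$ forces $\dot{B}_\nu \notin \mathcal{I}$. Fixing one such $\gamma$ and varying $\nu$ gives an uncountable antichain in $\PP$, contradicting Proposition \ref{prop:ccc}.
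\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forcing}]
We force with the dense subset of $\PP$ consisting of the countably supported conditions. Statement \ref{f:add} is \eqref{eq:add}, and statement \ref{f:BP} follows from Proposition \ref{prop:BP}.

For statement \ref{f:uB}, work in $V[G]$ and let $Y$ be universally Baire. We claim that for some $\gamma<\kappa$, the set $Y$ is the union of its Borel subsets with codes in $V[G_\gamma]$. Otherwise, for each $\gamma$ choose $x_\gamma \in Y$ outside that union, and take $X$ and $\mathcal{I}$ as in Lemma \ref{lem:limit}. Let $\mathbb{Q}$ be the algebra of Borel subsets of $\omega^\omega$ modulo $\mathcal{I}$. It is ccc and $\sigma$-complete, hence complete. Let $\dot{x}$ be the $\mathbb{Q}$-name such that the Boolean value of $\dot{x}(n) = m$ is the class of $\{x : x(n) = m\}$.

Take trees $T$ and $\tilde{T}$ for $Y$ and $\mathbb{Q}$ as in the definition of universal Baireness. There are $T' \in \{T,\tilde{T}\}$, a name $\dot{f}$, and a Borel set $B \notin \mathcal{I}$ forcing $(\dot{x},\dot{f}) \in [T']$. By the ccc, for each $n$ we can partition $B$ into countably many Borel sets outside $\mathcal{I}$, each deciding $\dot{f}(n)$. For $x \in B$, let $f_x(n)$ be the value decided by the piece containing $x$. For each $n$, the set of $x \in B$ with $(x \rest n, f_x \rest n) \notin T'$ is in $\mathcal{I}$. Removing these sets from $B$ leaves a Borel set $B' \notin \mathcal{I}$ with $B' \subset \p[T']$.

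The set $B'$ contains $x_\gamma$ for unboundedly many $\gamma$. These reals are in $Y$, so $T' = T$ and $B' \subset Y$. But $B'$ has a code in $V[G_\gamma]$ for all sufficiently large $\gamma$, contradicting the choice of the reals $x_\gamma$. This proves the claim, and statement \ref{f:uB} follows because $V[G_\gamma]$ has fewer than $\kappa$ reals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each of the theories extends ZF, so its consistency implies that of ZFC. Conversely, apply Theorem \ref{thm:forcing} with $\kappa = (2^\omega)^+$, which is at least $\omega_2$. The extension clearly satisfies theory \ref{main:proj}.

In the extension, let $M$ be the class of sets that are hereditarily definable from sequences of fewer than $\kappa$ ordinals. It is an inner model of ZF containing all reals. Because $\kappa$ is regular, $M$ is closed under sequences of length less than $\kappa$, so it satisfies $\DC_\lambda$ for all $\lambda<\kappa$. Every set of reals in $M$ has the Baire property, and this is witnessed by Borel codes, which are in $M$. So $M$ satisfies theory \ref{main:DC}.

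Every universally Baire set is in $M$ by statement \ref{f:uB} of Theorem \ref{thm:forcing}, and the collection $\uB$ is definable. So $L(\RR,\uB) \subset M$, and the extension satisfies theory \ref{main:uB}.
\end{proof}

Taking $\kappa = (\lambda^\omega)^+$ instead gives a model of ZF + $\DC_\lambda$ in which every set of reals has the Baire property, for any prescribed infinite cardinal $\lambda$ of the ground model.

\section{Proof of Theorem \ref{thm:CH}}\label{sec:CH}

We use three results of Schindler and Wilson.
\begin{itemize}
\item If $\kappa$ is virtually Shelah, then $\Col(\omega,\mathord{<}\kappa)$ forces that all sets of reals in $L(\RR,\uB)$ have the Baire property \cite[Proposition 5.2]{SW}.
\item If all universally Baire sets have the perfect set property, then $\omega_1$ is virtually Shelah in $L$ \cite[Lemmas 5.3 and 5.4]{SW}.
\item If a universally Baire set $Y$ has no perfect subset, then all subsets of $Y$ and of $Y^2$ are universally Baire \cite[Lemma 4.1]{SW}.
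\end{itemize}
The Levy collapse forces CH, so the first result shows that the consistency of statement \ref{ch:vS} implies that of statement \ref{ch:CH}. Statement \ref{ch:CH} implies statement \ref{ch:add}. By the second result, the following lemma completes the proof.

\begin{lem}
If $\addM = \omega_1$ and every set of reals in $L(\RR,\uB)$ has the Baire property, then every uncountable universally Baire set has a perfect subset.
\end{lem}
\begin{proof}
Suppose that $Y$ is a counterexample, and take distinct reals $y_\nu \in Y$ for $\nu<\omega_1$. By the third result, the resulting wellordering of these reals is universally Baire, and so is every set of them. Hence $L(\RR,\uB)$ contains every subset of $\omega_1$, and therefore every $\omega_1$-sequence of Borel codes.

Take meager Borel sets $B_\nu$ $(\nu<\omega_1)$ whose union $B$ is not meager. For $x \in B$ let $\rho(x)$ be the least $\nu$ with $x \in B_\nu$. The relation
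\[ R = \{(x,y) \in B^2 : \rho(x) \le \rho(y)\} \]
is in $L(\RR,\uB)$, so it has the Baire property. For each $y$ the set $\{x : (x,y) \in R\}$ is meager, so $R$ is meager by the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Ke}. Then $B^2 = R \cup R^{-1}$ is meager, and by the same theorem $B$ is meager, a contradiction.
\end{proof}

\end{document}
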